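\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{ques}[theo]{Question}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\LL}{\underline{\Lambda}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
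\newcommand{\ee}{\mathbf e}
\newcommand{\ff}{\mathbf f}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Op}{\mathrm O^+(\Lambda)}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Hyperk\"ahler families with prescribed topology]{Hyperk\"ahler families with prescribed topology and complex structures on K3 bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which smooth fibre bundles over a compact Riemann surface are holomorphic families of irreducible holomorphic-symplectic manifolds: exactly those that carry fibrewise hyperk\"ahler metrics.
For K3 surfaces we show that every representation into the orientation-preserving isometry group of the K3 lattice is the monodromy of a holomorphic family, also when nodal fibres are prescribed.
As an application we answer Yau's question on the existence of complex structures for total spaces of symplectic K3 bundles over surfaces, provided that the second homology has no $2$-torsion, and in all cases after a finite cover.
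\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over a fixed compact Riemann surface $C$, polarized families of projective manifolds have very restricted topology. Their rational monodromy representations are semisimple, and only finitely many of each rank occur \cite{Del87}.
For K3 surfaces, and more generally for irreducible holomorphic-symplectic (IHS) manifolds, it is natural to drop the polarization. New families then appear, the first being the twistor family of a hyperk\"ahler metric.

In the spirit of the constructions of Blanchard and Calabi with tori \cite{Bla56,Cal58}, pullbacks of twistor families were used by LeBrun \cite{LeB99} and Fei \cite{Fei16} to produce non-K\"ahler complex manifolds.
D\'eev \cite{Dee18} observed that the period domain contains many other compact curves, and Greb--Schwald \cite[Theorem~4.4]{GS} proved that each holomorphic map from $C$ to the K3 period domain is the period map of a family.
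All these families have trivial monodromy on $H^2$.
Infinite monodromy occurs in polarized families and in suspensions of automorphisms \cite{Mag}, but there it preserves a positive vector or a positive two-plane.
Smooth bundles with K3 fibres are subject to no such restriction, and their total spaces form a natural test class for the following problem.

\begin{ques}[{\cite[Problem~52]{Yau93}}]\label{q:yau}
Does every closed almost complex manifold of real dimension at least six admit a complex structure?
\end{ques}

Recently this has been answered for $S^6$, see \cite{Eng26,Via26}, but it is open in general. For bundles one can ask for more.

\begin{ques}\label{q:fib}
Which smooth fibre bundles over $C$ are holomorphic families of IHS manifolds? Which representations of $\pi_1(C)$ are monodromies of holomorphic families of K3 surfaces?
\end{ques}

We give a complete answer to Question~\ref{q:fib} and deduce a positive answer to Question~\ref{q:yau} for a large class of K3 bundles over surfaces of any genus.

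\subsection{Holomorphic structures on smooth families}
In a holomorphic family of IHS manifolds the fibres carry smoothly varying Ricci-flat metrics. This turns out to be the only obstruction.

\begin{thm*}[\ref{t:smooth} and Corollary~\ref{c:iff}]
Let $f\colon M\to C$ be a smooth fibre bundle with closed simply connected fibres of dimension $4n$ over a compact Riemann surface.
Then $M$ has a complex structure making $f$ a holomorphic family of IHS manifolds if and only if the fibres admit smoothly varying metrics with holonomy $\mathrm{Sp}(n)$.
In this case there are infinitely many deformation classes of such complex structures.
\end{thm*}

In particular, the answer does not depend on the complex structure of $C$. No assumption on the deformation type of the fibre is needed.

\subsection{The monodromy of K3 fibrations}
Let $\Lambda$ be the K3 lattice and $\Op$ the group of isometries that preserve the orientation of positive three-spaces. The monodromy of any smooth K3 bundle lies in $\Op$, and the local monodromy of a Lefschetz degeneration is the reflection in a $(-2)$-class. We prove the converse.

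\begin{thm*}[\ref{t:mono}]
Let $S\subset C$ be finite, and let $\rho\colon\pi_1(C\setminus S)\to\Op$ be a homomorphism that sends a small loop around each point of $S$ to the reflection in a $(-2)$-class.
Then $\rho$ is the monodromy of a holomorphic K3 fibration $X\to C$ with smooth compact total space, with one node in each fibre over $S$ and no other critical points.
\end{thm*}

For instance, every finitely generated subgroup of $\Op$ is the monodromy group of a holomorphic family of smooth K3 surfaces over a compact curve.

\subsection{Complex structures on total spaces of K3 bundles}
For an arbitrary smooth K3 bundle we do not know how to find complex structures on all fibres at once. Using surgery in dimension six, we can nevertheless treat its total space. We write $T_f$ for the vertical tangent bundle.

\begin{thm*}[\ref{t:yau}]
Let $f\colon M\to\Sigma$ be a smooth K3 bundle over a closed oriented surface with $p_1(M)+2e(T_f)=0$.
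If $H_2(M;\Z)$ has no $2$-torsion, then $M$ admits a complex structure. In any case, a finite cover of $M$ does.
\end{thm*}

The relation $p_1+2e=0$ holds for all holomorphic families, for all symplectic K3 bundles, and for every smooth K3 bundle with $H_2(M;\Z)\cong\Z$. We do not know whether it holds always, nor whether the torsion hypothesis can be removed.

\subsection{Period maps with monodromy}
All three results rest on the construction of holomorphic sections of a flat bundle of period domains. Such a bundle is open in a bundle of projective quadrics. The latter has many sections, and the difficulty is to keep one of them inside the open subset over all of $C$.
We start from a smooth section and give it a double pole, in the direction of a twistor conic, at each point of a fine net. Much smaller simple poles at the same points then absorb its failure to be holomorphic. The result stays uniformly close to the twistor conics (Theorem~\ref{t:section}).

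Cancelling an obstruction by inserting many small bubbles is an idea of Taubes \cite{Tau82}. It was used for Runge-type theorems by Donaldson \cite{Don93} and Gournay \cite{Gou}, and its algebraic counterpart is the smoothing of combs as in \cite{GHS03}; see \cite{DGX26} for recent approximation results for projective rationally connected fibrations. We give a direct proof of the statement we need.
To pass from a period map to a K3 fibration in Section~\ref{s:mono}, we use the gluing argument of Greb--Schwald \cite[Section~4]{GS}.

\part{Preliminaries}

\section{IHS families, K3 surfaces and six-manifolds}

This section fixes notation and records the known results that we use. Base surfaces are always connected.

\subsection{Families and period sections}\label{ss:fam}
An \emph{IHS manifold} is a simply connected compact K\"ahler manifold whose holomorphic $2$-forms are the multiples of a symplectic form $\sigma$. It has no holomorphic vector fields or $1$-forms, and $H^{0,1}=0$. Its second cohomology carries the Beauville--Bogomolov form $\la\cdot,\cdot\ra$, of signature $(3,b_2-3)$. Its deformations are unobstructed, and $H^{2,0}$ gives a local isomorphism from the Kuranishi space to the quadric of isotropic lines in $H^2(-;\C)$.
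Each K\"ahler class contains a unique Ricci-flat metric, which has holonomy $\mathrm{Sp}(n)$. The parallel $2$-forms of this metric span a positive three-space $P\subset H^2(-;\R)$, and $H^{2,0}$ identifies the two-sphere of parallel complex structures with the conic of isotropic lines in $P_\C$. For all this see \cite{GHJ03}.

A \emph{smooth family} of IHS manifolds is a smooth fibre bundle $f\colon M\to C$ with a smooth complex structure on $T_f$ that makes every fibre an IHS manifold. It is a \emph{holomorphic family} if this structure is induced by a complex structure on $M$ for which $f$ is holomorphic.
For a vector bundle $V$ with a non-degenerate symmetric form, $Q(V)\subset\PP(V)$ denotes the bundle of isotropic lines.
A smooth family determines the flat holomorphic bundle $V=R^2f_*\C\otimes\cO_C$ and a smooth section $H^{2,0}$ of $Q(V)$, its \emph{period section}.

\subsection{K3 surfaces}\label{ss:k3}
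Let $\Lambda=U^{3}\oplus E_8(-1)^{2}$ and $\Omega=\{[x]\in Q(\Lambda_\C)\mid\la x,\bar x\ra>0\}$. A \emph{root} is a vector $\delta$ with $\la\delta,\delta\ra=-2$; its reflection $s_\delta$ lies in $\Op$.
We fix an orientation of the positive three-spaces of $\Lambda_\R$. By a \emph{marking} of a K3 surface we always mean an isometry $H^2\to\Lambda$ for which $(\operatorname{Re}\sigma,\operatorname{Im}\sigma,\kappa)$ is positively oriented, where $\kappa$ is a K\"ahler class.
The first three of the following facts can be found in \cite{Huy16}, the last two in \cite{Ati58,BR75,BW74}.
\begin{enumerate}[label=(\alph*)]
\item\label{k:surj} Each point of $\Omega$ is the period of a marked K3 surface.
\item\label{k:uniq} Marked K3 surfaces have no non-trivial automorphisms. If the period is orthogonal to no root, it determines the marked surface.
\item\label{k:conn} The moduli space of marked K3 surfaces is connected.
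\item\label{k:flop} Let $Y$ be a marked K3 surface whose Picard group is generated by the class $\delta$ of a smooth rational curve. In a deformation of $Y$ over a disc with period map transverse to $\delta^\perp$, this curve has normal bundle $\cO(-1)^{2}$. Flopping it yields another holomorphic family of K3 surfaces.
\item\label{k:node} Let $Y_0$ be obtained from $Y$ by contracting this curve. Contraction in families identifies the Kuranishi space of $Y_0$ with the quotient by $s_\delta$ of that of $Y$, viewed as a germ in $\Omega$. Away from $\delta^\perp$ the fibres are unchanged, and the covering involution changes their markings by $s_\delta$. Near the node the Kuranishi family of $Y_0$ has the form $z_1^2+z_2^2+z_3^2=\lambda$, where $\lambda$ is a coordinate defining the branch divisor.
\end{enumerate}

\subsection{Results from differential topology}\label{ss:top}
Let $K$ be the oriented four-manifold underlying a fixed marked K3 surface, so that $H_2(K;\Z)=H^2(K;\Z)=\Lambda$.
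\begin{enumerate}[label=(\Alph*)]
\item\label{t:don} Every diffeomorphism of $K$ acts on $\Lambda$ by an element of $\Op$ \cite{Don90}. If it acts trivially, it is smoothly pseudo-isotopic to the identity \cite[Theorem~1]{Kre79}.
\item\label{t:bk} Suppose that the vertical tangent bundle of a smooth $K$-bundle has a spin$^c$ structure restricting to the spin structure on the fibres. Then $c_1(D)\equiv w_2(H^+)\bmod 2$, where $D$ is the index of the family of Dirac operators and $H^+$ is the bundle of self-dual harmonic forms. This is a theorem of Baraglia--Konno \cite[Corollary~1.3]{BK}, which applies because the Seiberg--Witten invariant of $K$ is odd.
\item\label{t:wall} Let $Y$ be a closed, oriented, simply connected spin six-manifold with $H_2(Y;\Z)=\Lambda$ and $H_3(Y;\Z)=0$. Its trilinear cup form $\mu$ and the linear form $p$ given by $p_1(Y)$ satisfy
\[\mu(x,x,y)\equiv\mu(x,y,y)\bmod 2,\qquad p(x)\equiv4\mu(x,x,x)\bmod 24.\]
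Two such manifolds with the same pair $(\mu,p)$ are related by an orientation-preserving diffeomorphism inducing the identity on $\Lambda$ \cite{Wal66,Zhu00}.
\end{enumerate}
We denote by $\cW$ the group of all pairs $(\mu,p)$, with $\mu$ symmetric, that satisfy these congruences.

\subsection{Smooth flops}\label{ss:flop}
Let $R$ be an oriented embedded two-sphere with trivial normal bundle in an oriented six-manifold $Y$. Identify a tubular neighbourhood of $R$, preserving orientations, with a disc bundle in $\cO_{\PP^1}(-1)^2$, and replace it by the other small resolution of the node. We call the result $Y'$ a \emph{flop} of $Y$ along $R$.

Since only a submanifold of codimension four is changed, $Y$ and $Y'$ have the same fundamental group and the same $H^2$ with any local coefficients. If $Y$ is closed, then for classes $\alpha,\beta,\gamma$ of degree two
\begin{equation}\label{e:flop}
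\int_{Y'}\alpha\beta\gamma=\int_Y\alpha\beta\gamma-\alpha(R)\beta(R)\gamma(R),\qquad
\int_{Y'}p_1\alpha=\int_Yp_1\alpha-4\alpha(R).
\end{equation}
These are the usual formulas for an algebraic flop. They hold in general, and for any invariant pairing of coefficient systems, because near $R$ each class is represented by a multiple of one fixed integral cocycle and the differences are computed locally.

\part{Holomorphic families and complex structures}

\section{Existence of holomorphic sections near a bundle of conics}

Let $C$ be a compact Riemann surface and $G$ a group of automorphisms of $C$ of order at most two. The case $|G|=2$ is needed only for nodal fibres. Let $V$ be a holomorphic $G$-bundle on $C$ with an invariant non-degenerate holomorphic symmetric form.

\begin{defi}[Conic splittings]
A \emph{conic splitting} of $V$ consists of smooth $G$-invariant complex subbundles
\[V=L\oplus W\oplus L',\qquad N\subset W,\]
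where $L$ and $L'$ are isotropic line bundles, $W=(L\oplus L')^\perp$, and $N$ is a nowhere isotropic line bundle. Its \emph{bundle of conics} is $Q_0=Q(L\oplus N\oplus L')\subset Q(V)$.
\end{defi}

\begin{theo}[Sections near conics]\label{t:section}
Let a conic splitting be given, and let $Z\subset C$ be a finite $G$-invariant set containing all points with non-trivial stabilizer. Assume that $L$, $W$ and $L'$ are holomorphic near $Z$.
Then every neighbourhood $\cU$ of $Q_0$ in $Q(V)$ contains a $G$-invariant holomorphic section that agrees with $L$ to first order along $Z$. The corresponding line subbundle of $V$ can be chosen of arbitrarily negative degree.
\end{theo}

We fix invariant metrics and unitary connections. The constants implied by $\lesssim$ and $O(\cdot)$ do not depend on the small parameter $\eps>0$. An \emph{$\eps$-net} is a $G$-invariant set $\cP\subset C$ whose points have mutual distance at least $\eps$ and which comes within $2\eps$ of every point of $C$. The proof uses the following lemma, which is established afterwards.

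\begin{lemm}[Solving $\db$ with many simple poles]\label{l:dbar}
Let $E$ be a holomorphic $G$-bundle on $C$. For small $\eps$ and every $\eps$-net $\cP$ there is a $G$-equivariant linear operator $\mathsf R$, from bounded measurable $E$-valued $(0,1)$-forms to continuous sections of $E$ over $C\setminus\cP$, such that on $C\setminus\cP$
\[\db\,\mathsf Rg=g,\qquad|\mathsf Rg(z)|\lesssim\Bigl(\eps|\log\eps|+\frac{\eps^2}{d(z,\cP)}\Bigr)\|g\|_\infty .\]
\end{lemm}

\begin{proof}[Proof of Theorem~\ref{t:section}]
For small $\eps$, a point at distance at least $\eps$ from $Z$ has an $\eps$-separated orbit. Hence a maximal invariant $\eps$-separated set $\cP$ of such points is an $\eps$-net, and $G$ acts freely on it.
All local choices below are made at one point of each orbit and transported by $G$. They are derived from finitely many fixed charts and frames, so that they obey uniform bounds.
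For $p\in\cP$ choose a holomorphic coordinate $z_p$ centred at $p$ with $|dz_p(p)|=1$. Let $\chi_p$ be a cut-off function that equals $1$ on $D_p=\{|z_p|\le\eps/10\}$, is supported in $\{|z_p|<\eps/5\}$, and satisfies $|d\chi_p|\lesssim\eps^{-1}$. The supports are pairwise disjoint.

\smallskip\noindent\emph{Step 1: making the splitting holomorphic on the discs.}
Let $\db_0$ be the block diagonal part of the operator $\db$ of $V$. It defines a second holomorphic structure on $V$, for which the form and the three summands are holomorphic. The difference $\db-\db_0$ takes values in $\mathfrak{so}(V)$ and vanishes near $Z$.

Comparing holomorphic orthonormal frames for the two structures, we find near each $p\in\cP$ an orthogonal automorphism $h_p$ of $V$ with
\[h_p(p)=1,\qquad\db\circ h_p=h_p\circ\db_0,\qquad\nabla h_p=O(1).\]
If $\db=\db_0$ near the support of $\chi_p$, we take $h_p=1$. Put $h=\exp(\sum_p\chi_p\log h_p)$. Then $h$ is orthogonal, $h=1+O(\eps)$ and $\nabla h=O(1)$. Therefore
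\[h^{-1}\circ\db\circ h=\db_0+\alpha,\qquad\alpha=O(1).\]
The form $\alpha$ vanishes on every $D_p$. Moreover, $\alpha=0$ and $h=1$ on a neighbourhood $B$ of $Z$ that is independent of $\eps$.

\smallskip\noindent\emph{Step 2: the equation.}
Let $E=\Hom(L,W)\otimes\cO(-2Z)$, with the holomorphic structure given by $\db_0$. Let $u$ and $u'$ be local $\db_0$-holomorphic frames of $L$ and $L'$ with $\la u,u'\ra=1$. For $w\in E$, write $w(u)\in W$ for the value on $u$ of the image of $w$ in $\Hom(L,W)$. The vector
\[x=u+w(u)-\tfrac12\la w(u),w(u)\ra u'\]
is isotropic, and the line $\ell(w)=\C x$ does not depend on $u$.

Now let $w$ be a section. The form $(\db_0+\alpha)x-\la\alpha x,u'\ra x$ is orthogonal to $x$ and has no $L$-component. As $\la u',x\ra=1$, it vanishes as soon as its $W$-component does. Thus $\ell(w)$ is holomorphic for $\db_0+\alpha$ if
\[(\db w)(u)=\la\alpha x,u'\ra\,w(u)-(\alpha x)_W .\]
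We write this equation as $\db w=\cF(w)$. The map $\cF$ is fibrewise polynomial of degree at most three. It vanishes over $B$ and over the discs $D_p$. Since $E\to\Hom(L,W)$ has bounded inverse outside $B$, the coefficients of $\cF$ are $O(1)$.

\smallskip\noindent\emph{Step 3: solving the equation.}
Near each $p\in\cP$ choose a holomorphic section $\nu_p$ of $E$ such that $\nu_p(p)$ is a unit vector in $\Hom(L,N)\otimes\cO(-2Z)$. Put
\[w_0=\sum_{p\in\cP}\chi_p\,\frac{\eps^3}{z_p^2}\,\nu_p,\qquad b=\db w_0\quad\text{on }C\setminus\cP .\]
Then $b=O(1)$, and $w_0=O(\eps)$ outside the discs $D_p$. We look for a solution $w=w_0+\mathsf Rg$, that is, for a fixed point of
\[g\longmapsto\cF(w_0+\mathsf Rg)-b .\]
Choose a constant $c$, independent of $\eps$, that bounds $|\cF(w)|+\|b\|_\infty$ for all $|w|\le1$.
Outside the discs, Lemma~\ref{l:dbar} gives $|\mathsf Rg|\lesssim\eps|\log\eps|\,\|g\|_\infty$, and inside them $\cF=0$. So for small $\eps$ our map preserves the ball of radius $c$ in the space of bounded invariant forms, and its Lipschitz constant there is $O(\eps|\log\eps|)$.
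It therefore has a fixed point. The resulting invariant section $w$ solves $\db w=\cF(w)$ on $C\setminus\cP$ and is smooth there by elliptic regularity.

\smallskip\noindent\emph{Step 4: the position of the solution.}
On $D_p\setminus\{p\}$ the section $w$ is holomorphic, and
\[w=\eps^3z_p^{-2}\nu_p+O\bigl(\eps|\log\eps|+\eps^2|z_p|^{-1}\bigr).\]
It has a double pole at $p$ with non-isotropic leading coefficient. Hence $z_p^4x$ extends holomorphically over $p$, with value a non-zero multiple of $u'$.
It follows that $\ell(w)$ extends to a line subbundle over all of $C$. Its projection to $L$ vanishes to order four at each point of $\cP$ and nowhere else, so $\deg\ell(w)=\deg L-4|\cP|$.

Outside the discs $\{|z_p|\le\eps^{5/4}\}$ we have $w=O(\eps^{1/2})$, so that $\ell(w)$ is close to $L\subset Q_0$. Inside such a disc,
\[w=\eps^3z_p^{-2}\bigl(\nu_p+O(\eps^{1/4})\bigr).\]
There $\ell(w)$ lies on the conic $Q(L\oplus N'\oplus L')$, where $N'\subset W$ is a line at distance $O(\eps^{1/4})$ from $N$. This conic depends continuously on $N'$. Hence the distance from $\ell(w)$ to $Q_0$ tends to zero with $\eps$, uniformly on $C$.

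Consequently $h(\ell(w))$ is an invariant holomorphic section of $Q(V)$ that lies in $\cU$ for small $\eps$, and its degree tends to $-\infty$. Near $Z$ we have $h=1$, and $w$ is a holomorphic section of $E$. So $w(u)$ vanishes to second order along $Z$, which gives the first-order agreement with $L$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:dbar}]
Let $\mathsf H$ be the harmonic projection on $E$-valued $(0,1)$-currents, and let $\Gamma$ be the Green operator followed by $\db^*$. Then $\db\Gamma=1-\mathsf H$ and $\Gamma\mathsf H=0$. The operator $\Gamma$ is pseudodifferential of order $-1$, so its kernel satisfies $|k(z,\zeta)|\lesssim d(z,\zeta)^{-1}$ and $|\nabla k(z,\zeta)|\lesssim d(z,\zeta)^{-2}$.

Partition $C$ into measurable cells $C_p$, $p\in\cP$, with $C_p$ contained in the closed ball of radius $2\eps$ about $p$. Writing $\tau$ for parallel transport to $p$ along shortest geodesics, we replace $g$ by the sum of point masses
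\[\mathsf Tg=\sum_p\Bigl(\int_{C_p}\tau g\,dA\Bigr)\delta_p .\]
Then
\[\Gamma(g-\mathsf Tg)(z)=\sum_p\int_{C_p}\bigl(k(z,\zeta)-k(z,p)\tau\bigr)g(\zeta)\,dA(\zeta).\]
Let $\|g\|_\infty\le1$. A term with $d(z,p)\ge4\eps$ is $O(\eps^3d(z,p)^{-2})$, and since $\cP$ is $\eps$-separated these terms add up to $O(\eps|\log\eps|)$. There are $O(1)$ other terms, each of size $O(\eps+\eps^2/d(z,\cP))$. So $\Gamma(1-\mathsf T)$ obeys the estimate claimed for $\mathsf R$.

Pairing with a basis of harmonic forms shows that $\|\mathsf H(1-\mathsf T)g\|_\infty\lesssim\eps\|g\|_\infty$. In particular, $\mathsf{HT}=1+O(\eps)$ on harmonic forms. Hence there is a unique harmonic form $\eta$ with $\mathsf{HT}\eta=\mathsf H(1-\mathsf T)g$, and $\|\eta\|_\infty\lesssim\eps\|g\|_\infty$. Put
\[\mathsf Rg=\Gamma(g-\mathsf Tg-\mathsf T\eta)=\Gamma(1-\mathsf T)(g+\eta).\]
The second expression gives the estimate. The first gives $\db\,\mathsf Rg=g-\mathsf Tg-\mathsf T\eta$, which equals $g$ away from $\cP$. Averaging over $G$ makes $\mathsf R$ equivariant.
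\end{proof}

\section{Holomorphic structures on smooth families of IHS manifolds}

\begin{theo}[Realization of smooth families]\label{t:smooth}
Let $f\colon M\to C$ be a smooth family of IHS manifolds over a compact Riemann surface. Then $M$ has complex structures for which $f$ is a holomorphic family of IHS manifolds, with fibres deformation equivalent to the given ones and with $f_*\Omega^2_{M/C}$ of arbitrarily negative degree.
\end{theo}

\begin{rema}[Invariants of the total space]\label{r:inv}
Let $d=\deg f_*\Omega^2_{M/C}$, let $g$ be the genus of $C$, and let $2n$ be the complex dimension of the fibres. The sheaf $R^{2j}f_*\cO_M$ is a line bundle of degree $-jd$ for $0\le j\le n$, and the odd direct images vanish. Therefore
\[\chi(M,\cO_M)=(n+1)(1-g)-\tbinom{n+1}2d,\]
and we obtain infinitely many deformation classes. For $d<0$ the manifold is not K\"ahler, since a K\"ahler class would polarize the variation of Hodge structure and force $d\ge0$.
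\end{rema}

\begin{proof}[Proof of Theorem~\ref{t:smooth}]
By the stability theorem of Kodaira--Spencer \cite{KS60} and a partition of unity on $C$, the fibres carry smoothly varying K\"ahler forms. The Ricci-flat metrics in their classes $\kappa$ vary smoothly too, by the implicit function theorem. On $V=R^2f_*\C\otimes\cO_C$ we obtain the conic splitting
\[L=H^{2,0},\qquad W=H^{1,1},\qquad L'=H^{0,2},\qquad N=\C\kappa .\]
By Section~\ref{ss:fam}, a point $q\in Q_0$ over $z\in C$ is the period of a unique parallel complex structure $I_q$ on $M_z$, and $I_q$ depends smoothly on $q$.

We extend this family to a neighbourhood of $Q_0$. The dimensions of the groups $H^j((M_z,I_q),T)\cong H^{1,j}$ do not depend on $q$. Hence the harmonic representatives of $H^1(T)$ form a smooth vector bundle $\cH\to Q_0$, and the Green operators $\mathsf G$ depend smoothly on $q$ \cite{KS60}.
For $a$ in a uniform neighbourhood of the zero section of $\cH$, Kuranishi's equation $\varphi=a+\frac12\db^*\mathsf G[\varphi,\varphi]$ has a unique small solution. This solution is smooth in $a$ and holomorphic along the fibres of $\cH$. By unobstructedness it defines a complex structure on $M_z$, which is IHS for small $a$. Let $\Pi(a)\in Q(V_z)$ be its period.

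By the local Torelli theorem and the compactness of $Q_0$, the map $\cH_q\ni a\mapsto(q,\Pi(a))$ is a diffeomorphism from a neighbourhood of the zero section onto a neighbourhood of the diagonal in $Q_0\times_CQ(V)$. Choose a small neighbourhood $\cU$ of $Q_0$ in $Q(V)$ with a smooth retraction $r\colon\cU\to Q_0$ over $C$. For $y\in\cU$ over $z$, the pair $(r(y),y)$ then determines an IHS structure $I_y$ on $M_z$. It has period $y$ and depends smoothly on $y$.

Theorem~\ref{t:section}, with $G$ trivial and $Z$ empty, provides holomorphic sections $x\colon C\to\cU$ of arbitrarily negative degree. The structures $I_{x(z)}$ make $f$ a smooth family with period section $x$, and the next lemma completes the proof.
\end{proof}

\begin{lemm}[Holomorphic periods suffice]
A smooth family of IHS manifolds over a Riemann surface whose period section is holomorphic is a holomorphic family.
\end{lemm}

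\begin{proof}
Trivialize the bundle over a disc with coordinate $z$. Choose smoothly varying holomorphic-symplectic forms $\sigma_z$ whose cohomology classes depend holomorphically on $z$. Then $\tau=\partial\sigma_z/\partial\bar z$ is exact on each fibre. It has no $(0,2)$-component, as one sees by differentiating $\sigma_z(\eta_z,\eta'_z)=0$ for vertical fields $\eta_z,\eta'_z\in T^{0,1}=\ker\sigma_z$.

Since $H^{0,1}=0$, we can write $\tau=d\beta$ with $\beta$ of type $(1,0)$. There are no holomorphic $1$-forms, so $\beta=\db^*\mathsf G\tau^{1,1}$, and $\beta$ is smooth in $z$. Define the vertical $(1,0)$-field $\xi$ by $\iota_\xi\sigma_z=-\beta$, and put $Y=\partial/\partial\bar z+\xi$. The Lie derivative of the vertical form $\sigma_z$ along $Y$ is $\tau-d\beta=0$. Thus $[Y,\cdot\,]$ preserves $T^{0,1}$, and $T^{0,1}\oplus\C Y$ is involutive. By the Newlander--Nirenberg theorem it defines a complex structure with the required properties over the disc.

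Two lifts of $\partial/\partial\bar z$ that preserve $T^{0,1}$ differ, modulo $T^{0,1}$, by a fibrewise holomorphic vector field, which must vanish. So the local complex structures agree on overlaps.
\end{proof}

\begin{coro}[Answer to the first part of Question~\ref{q:fib}]\label{c:iff}
A smooth bundle over $C$ with closed simply connected fibres of dimension $4n$ underlies a holomorphic family of IHS manifolds if and only if it has a smooth fibrewise metric with holonomy $\mathrm{Sp}(n)$.
\end{coro}

\begin{proof}
Necessity was seen at the beginning of the proof of Theorem~\ref{t:smooth}. Conversely, the parallel complex structures of such a metric form an $S^2$-bundle over $C$. It has a section because $S^2$ is simply connected, and a section is a smooth family of IHS manifolds.
\end{proof}

\section{K3 fibrations with prescribed monodromy}\label{s:mono}

\begin{theo}[Realization of monodromy]\label{t:mono}
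Let $C$ be a compact Riemann surface and $S\subset C$ a finite, possibly empty set. Let $\rho\colon\pi_1(C\setminus S)\to\Op$ send a small loop around each point of $S$ to the reflection in a root.
Then there are a compact complex threefold $X$ and a holomorphic map $X\to C$ that restricts over $C\setminus S$ to a holomorphic family of K3 surfaces with monodromy $\rho$, and that has exactly one critical point, which is non-degenerate, over each point of $S$.
\end{theo}

\begin{proof}
If $S$ is empty, let $\hat C=C$ and let $G$ be trivial. Otherwise, let $\hat C\to C$ be the double cover defined by $\det\circ\rho$, with Galois group $G$. It is branched exactly over $S$.
The local system defined by $\rho$ pulls back and extends to a $G$-equivariant local system $\LL$ on $\hat C$. At a ramification point, the involution acts on the stalk by the given reflection. Put $V=\LL\otimes\cO_{\hat C}$, and let $\cU\subset Q(V)$ be the open subbundle with fibre $\Omega$.

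\smallskip\noindent\emph{Step 1: the period section.}
Let $Z$ consist of the ramification points and one further $G$-orbit. At each point of $Z$ choose, equivariantly, a point $[u_0]\in\Omega$ with $\la u_0,\bar u_0\ra=1$ and a real unit vector $\nu\perp u_0$ such that $(\operatorname{Re}u_0,\operatorname{Im}u_0,\nu)$ is positively oriented.
At a ramification point with reflection $s_\delta$ we require $u_0^\perp\cap\Lambda=\Z\delta$ and $\nu\perp\delta$. On the further orbit we require $u_0^\perp\cap\Lambda=0$.

Extend the pair $([u_0],\nu)$ constantly near $Z$. The space of such oriented pairs is an $S^2$-bundle over the contractible space of positive three-spaces, so it is simply connected, and it is preserved by $\Op$. Working on $C\setminus S$, we can therefore extend our choice to a smooth $G$-invariant field $(L,\nu)$ on $\hat C$. With $L'=\bar L$ and $N=\C\nu$ this is a conic splitting. Its conics come from positive three-spaces and hence lie in $\cU$.

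Near a ramification point choose a coordinate $t$ in which the involution is $t\mapsto-t$, and a radial cut-off function $\chi$ equal to $1$ near $t=0$. Keeping $L'$ and $N$, we replace $L$ by the span of
\[u(t)=u_0+\chi t\,\delta+\chi^2t^2\,\bar u_0 .\]
This vector is isotropic and orthogonal to $\nu$, and $u(-t)=s_\delta u(t)$. If the support of $\chi$ is small, the new conics still lie in $\cU$. The new splitting is holomorphic near $Z$.

Theorem~\ref{t:section} now gives an invariant holomorphic section $x$ of $\cU$. At each ramification point it passes through $[u_0]$ transversally to $\delta^\perp$. On the further orbit it is orthogonal to no non-zero lattice vector. By the identity theorem, the points at which $x$ is orthogonal to a root thus form a countable set. Let $J\supset S$ be its image in $C$.

\smallskip\noindent\emph{Step 2: local families.}
Near a point of $C\setminus S$ there is a marked family with period section $x$: take a surface given by \ref{k:surj} of Section~\ref{ss:k3} and pull back its Kuranishi family.

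At a point of $S$, take a marked K3 surface $Y$ with period $[u_0]$. Its Picard group is generated by a smooth rational curve of class $\pm\delta$. By \ref{k:node}, the equivariant germ $x$ descends to a map from the disc with coordinate $t^2$ to the Kuranishi space of $Y_0$. This map is transverse to the branch divisor, because $x$ is transverse to $\delta^\perp$. The pulled-back family therefore has smooth total space and a single, non-degenerate critical point. Over the punctured disc its local system is the one defined by $\rho$, and its period section is $x$.

\smallskip\noindent\emph{Step 3: gluing.}
Here we follow \cite[Section~4]{GS} and glue along curves that avoid $J$. Choose a triangulation of $C$ such that each closed triangle lies in the domain of one of the local families. By Baire's theorem, after applying a small diffeomorphism we may assume that the one-skeleton misses the countable set $J$.

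At a point shared by two triangles, the fibres of the two families are isomorphic as marked surfaces by \ref{k:uniq}. Near this point both families are pulled back from the same Kuranishi family by the same map, which is determined by $x$. So they are isomorphic there.
Isomorphisms of marked families are unique, again by \ref{k:uniq}. They therefore fit together along the edges and satisfy the cocycle condition at the vertices, and the local families glue to the required fibration.
\end{proof}

\section{Total spaces of smooth K3 bundles}

Throughout this section, $f\colon M\to\Sigma$ is a smooth $K$-bundle over a closed oriented surface. By \ref{t:don} its monodromy $\rho$ maps $\pi=\pi_1(\Sigma)$ to $\Op$. We write $\LL$ for the associated local system, $\Lambda_\pi$ for the group of coinvariants, and $F\in H^2(M;\Z)$ for the class of a fibre.
As $K$ has no odd cohomology, the Serre spectral sequences of $f$ degenerate. In particular, $\Lambda_\pi$ is a subgroup of $H_2(M;\Z)$ with quotient $\Z$.

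\begin{theo}[Complex structures on K3 bundles]\label{t:yau}
Assume that $p_1(M)+2e(T_f)=0$ in $H^4(M;\Z)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $H_2(M;\Z)$ has no $2$-torsion, then for every complex structure on $\Sigma$ the manifold $M$ is diffeomorphic to the total space of a holomorphic family of K3 surfaces over $\Sigma$.
\item In general, this conclusion holds for the pullback of $M$ to some finite unramified cover of $\Sigma$.
\end{enumerate}
\end{theo}

\begin{rema}[When the hypothesis holds]\label{r:hyp}
Suppose that $T_f$ has a complex structure whose first Chern class vanishes on the fibres. Then $c_1(T_f)\in\Z F$, and so $p_1+2e=c_1^2=0$. This applies to holomorphic families. It also applies to bundles with a fibrewise symplectic form, since by Taubes' theorem \cite{Tau94} the canonical class of a symplectic form on $K$ is a Seiberg--Witten basic class, and hence zero.

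For an arbitrary bundle, $p_1+2e$ evaluates to $-48+48=0$ on the fibre and so lies in $H^2(\Sigma;\LL)\cong\Lambda_\pi$. Thus every smooth K3 bundle over $\Sigma$ with $H_2(M;\Z)\cong\Z$ has a complex total space.
\end{rema}

We compare $M$ with a holomorphic family $X$ that has the same monodromy. The two manifolds differ by smooth flops. We show that these can be taken along roots, and that flops along roots preserve the class of smooth families of K3 surfaces.

\subsection{The cubic forms generated by roots}
For $v\in\Lambda$ put $q(v)=\frac12\la v,v\ra$, and let $\phi(v)\in\cW$ be the pair
\[\mu(x,y,z)=\la v,x\ra\la v,y\ra\la v,z\ra,\qquad p(x)=4\la v,x\ra .\]
By \eqref{e:flop}, a flop along a sphere of class $v$ subtracts $\phi(v)$ from the invariants in \ref{t:wall}. Note that $\phi(-v)=-\phi(v)$.

\begin{lemm}\label{l:alg}
The elements $\phi(v)$ generate $\cW$. There is an $\Op$-equivariant surjection
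\[\Psi\colon\cW\to\Lambda,\qquad\Psi(\phi(v))=(q(v)+1)\,v,\]
and its kernel is generated by the elements $\phi(\delta)$, where $\delta$ is a root.
\end{lemm}

\begin{proof}
Let $(v_i)$ be a basis of $\Lambda$, and let $\mu_{ijk}$ and $p_i$ be the values of $(\mu,p)\in\cW$ on the dual basis. Subtracting multiples of $\phi(v_i+v_j+v_k)$, we remove the $\mu_{ijk}$ with distinct indices. The elements $\phi(v_i\pm v_j)$ have $(\mu_{iij},\mu_{ijj})=(\pm1,1)$, so by the first congruence they remove these coefficients. Finally, $\phi(v_i)$ and $\phi(2v_i)$ have $(\mu_{iii},p_i)=(1,4)$ and $(8,8)$, and by the second congruence they remove the rest.

Contracting two arguments of $\mu$ with the form of $\Lambda$ gives a vector $\operatorname{tr}\mu$. The map $\Psi=\frac14(2\operatorname{tr}\mu+p)$ has the stated values, so it is integral. It is onto because isotropic vectors generate $\Lambda$.

For the kernel it suffices to show that each homomorphism $\cW\to\Q/\Z$ vanishing on all $\phi(\delta)$ factors through $\Psi$. Let $\Phi(v)$ be its value on $\phi(v)$. The function $\Phi$ is odd, vanishes at $0$ and on the roots, and has degree at most three, in the sense that its fourth differences vanish. The functions $(q+1)\lambda$ with $\lambda\in\Hom(\Lambda,\Q/\Z)$ share these properties, and we must reduce $\Phi$ to zero by subtracting them.
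The third difference $T$ of $\Phi$ is a symmetric trilinear form, and oddness gives
\begin{equation}\label{e:odd}
\Phi(x+y)+\Phi(x-y)-2\Phi(x)=T(y,y,x).
\end{equation}
We will use that differences of roots generate $U^j\oplus E_8(-1)^2$ for every $j$. Indeed, each root of $E_8(-1)$ is such a difference, and adding an isotropic vector of $U^j$ to it gives another root.

\smallskip\noindent\emph{Step 1.}
Write $\Lambda=\Z\ee\oplus\Z\ff\oplus\Lambda'$, where $\ee,\ff$ are isotropic with $\la\ee,\ff\ra=1$. For a root $\delta\in\ff^\perp$, the vectors $\delta\pm\ff$ are roots. So \eqref{e:odd} shows that $T(\ff,\ff,\cdot)$ vanishes on $\ff^\perp=\Z\ff\oplus\Lambda'$. Newton's formula then gives, for $v\in\Lambda'$ and $n\in\Z$,
\[\Phi(\ee-\ff+v+n\ff)=\Phi_0(v)+n\,\Phi_1(v)+\tbinom n2\beta ,\]
with $\deg\Phi_0\le3$, $\deg\Phi_1\le2$ and $\beta$ constant. For $n=-q(v)$ the argument is a root, whence
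\begin{equation}\label{e:phi0}
\Phi_0=q\,\Phi_1-\tfrac{q(q+1)}2\,\beta .
\end{equation}
Let $B$ be the bilinear second difference of $\Phi_1$. Suppose that $a,b\in\Lambda'$ are orthogonal to $c,d\in\Lambda'$ and that $\la c,d\ra=1$. The fourth difference of \eqref{e:phi0} in these directions reads
\[B(a,b)=\bigl(\beta-B(c,d)\bigr)\la a,b\ra .\]
The lattice $\Lambda'$ is an orthogonal sum of four non-zero unimodular lattices. It follows that these summands are $B$-orthogonal, that $B=\alpha_i\la\cdot,\cdot\ra$ on the $i$-th of them, and that $\alpha_i+\alpha_j=\beta$ for $i\ne j$. So all $\alpha_i$ equal a single $\alpha$, with $2\alpha=\beta$.

On the vectors $\ee-\ff+v+n\ff$ the function $q+1$ takes the value $n+q(v)$. Subtracting $(q+1)\lambda$ with $\lambda(\ff)=\alpha$ therefore makes $\beta=0$ and $\Phi_1$ affine. Subtracting another such function, with $\lambda(\ff)=0$, makes $\Phi_1=0$. By \eqref{e:phi0}, $\Phi$ now vanishes on $\ee+\ff^\perp$, and by oddness also on $-\ee+\ff^\perp$.

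\smallskip\noindent\emph{Step 2.}
Now $T$ vanishes on $(\ff^\perp)^3$, so $B'(x,y)=\Phi(x+y)-\Phi(x)-\Phi(y)$ is bilinear on $\ff^\perp$. If $\delta,\delta'\in\ff^\perp$ are roots with $\la\delta,\delta'\ra=1$, their sum is a root, and so $B'(\delta,\delta')=0$.

For fixed $\delta$, these roots $\delta'$ generate $\ff^\perp$. Since multiples of $\ff$ may be added freely, it is enough to check this in $\Lambda'$. All roots of $\Lambda'$ are equivalent under isometries \cite[Chapter~14]{Huy16}, so we may assume that $\Lambda'=\Z\ee_1\oplus\Z\ff_1\oplus\Lambda''$ as above and $\delta=\ee_1-\ff_1$. Then the vectors $\ff_1+r$ and $-\ee_1+r$, where $r\in\Lambda''$ is a root, generate $\Lambda'$.

Hence $B'=0$. So $\Phi$ is linear on $\ff^\perp$, and it is zero there because it vanishes on the roots. Thus $\Phi(a\ee+y)$ vanishes for $y\in\ff^\perp$ and $a=-1,0,1$, and therefore equals $\binom{a+1}3T(\ee,\ee,\ee)$. Evaluating on a root $2\ee+r$ with $r\in\Lambda'$ gives $T(\ee,\ee,\ee)=0$. Therefore $\Phi=0$.
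\end{proof}

\subsection{Bundles with the same monodromy}
Let $K^\circ$ be the complement of an open ball $B^4\subset K$, and let $A=K^\circ\times D^2$, with corners smoothed. Both $A$ and $\partial A$ are simply connected, so by Smale's theorem \cite{Sma62} the manifold $A$ consists of one $0$-handle and $22$ handles of index two.

A \emph{filling} is a compact, oriented, simply connected six-manifold $A'$ with $\partial A'=\partial A$, such that $\Lambda=H_2(\partial A)\to H_2(A')$ is bijective and $H_j(A')=0$ for $j>2$. By the Mayer--Vietoris sequence, $A'\cup(-A)$ is a manifold as in \ref{t:wall}. Let $c(A')\in\cW$ be its invariant.
We have $c(A)=0$, since the double of $A$ bounds $A\times[0,1]$. A flop of $A'$ along a sphere of class $v$ is again a filling, as one sees by collapsing the sphere, and its invariant is $c(A')-\phi(v)$.

\begin{lemm}\label{l:fill}
Fillings with the same invariant are diffeomorphic relative to the boundary.
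\end{lemm}

\begin{proof}
By \ref{t:wall} the two closed manifolds are related by a diffeomorphism inducing the identity on $\Lambda$. It is enough to isotope it to be the identity on $A$. On the $0$-handle this is the disc theorem. The cores of the $2$-handles are homotopic to their images by the Hurewicz theorem, and hence isotopic to them by general position. Their framings can be matched because $\pi_2(\mathrm{SO}(4))=0$.
\end{proof}

Let $X\to\Sigma$ be a $K$-bundle, and embed $A$ in $X$ by a trivialization over a disc $D\subset\Sigma$. We write $X[v_1,\dots,v_m]$ for the result of flopping disjoint spheres in $A$ of classes $v_1,\dots,v_m$. Its diffeomorphism type has two properties.
\begin{enumerate}[label=(F\arabic*)]
\item\label{f1} It depends only on $\sum_j\phi(v_j)$, by Lemma~\ref{l:fill}.
\item\label{f2} It does not change when one $v_j$ is replaced by $\rho(\gamma)v_j$ with $\gamma\in\pi$. Indeed, the two spheres are freely homotopic in $X$, and hence isotopic in the complement of the other spheres.
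\end{enumerate}

\begin{prop}[Comparison by flops]\label{p:comp}
Let $M$ and $X$ be $K$-bundles over $\Sigma$ whose base fibres are identified with $K$ and whose monodromies on $\Lambda$ agree. Then there is an orientation-preserving diffeomorphism $M\cong X[v_1,\dots,v_m]$, for suitable $v_j\in\Lambda$, that is the identity on the base fibre and on $\pi$.
\end{prop}

\begin{proof}
We first compare $w_2$. The class $w_2(M)=w_2(T_f)$ vanishes on the fibres, so it is the reduction of $\epsilon F$ for some $\epsilon\in\{0,1\}$. For a spin$^c$ structure on $T_f$ with $c_1=\epsilon F$, the families index theorem gives
\[\deg D=\tfrac1{48}\int_M(c_1^3-c_1p_1)=\epsilon .\]
By \ref{t:bk}, $\epsilon\equiv w_2(H^+)[\Sigma]$. As $H^+$ is a maximal positive subbundle of $\LL_\R$, this number depends only on $\rho$. It is therefore the same for $M$ and $X$.

Decompose $\Sigma$ into a disc around the base point, bands, and the disc $D$. Over the first disc both bundles are products. Over each band they are given by two diffeomorphisms of $K$ with the same action on $\Lambda$, and these are pseudo-isotopic by \ref{t:don}. Taking the product of each pseudo-isotopy with an interval, we extend the identity to a diffeomorphism $h$ between the parts of $M$ and $X$ lying over $\Sigma\setminus\operatorname{int}D$.

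In trivializations over $D$, the boundary value of $h$ is a diffeomorphism of $K\times\partial D$. Homotopic circles in this five-manifold are isotopic. So after an isotopy $h$ maps $B^4\times\partial D$ to itself by a loop in $\mathrm{SO}(4)$.
Let $k$ be the centre of $B^4$, and extend $\{k\}\times D$ to a section $s$ of $M$. The image under $h$ of the part of $s$ outside $D$, together with $\{k\}\times D\subset X$, is a closed surface $s'$ of degree one over $\Sigma$. The bundles $TM|_s$ and $TX|_{s'}$ differ by our loop, and both have $w_2=\epsilon$. Hence the loop is null-homotopic, and $h$ extends over $B^4\times D$.

Thus $M$ is obtained from $X$ by replacing $A$ with a filling $A'$. By Lemma~\ref{l:alg} we can write $c(A')=-\sum_j\phi(v_j)$, and Lemma~\ref{l:fill} gives the claim.
\end{proof}

The diffeomorphism just constructed does not preserve fibres. To use the hypothesis on $e(T_f)$, we therefore express this class by cup products. We call $\omega\in H^2(M;f^*\LL)$ \emph{tautological} if it restricts on a fibre to the identity in $H^2(K;\Lambda)=\Hom(\Lambda,\Lambda)$. Such classes exist because the spectral sequence degenerates.

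\begin{lemm}[The vertical Euler class]\label{l:euler}
For every tautological $\omega$ and every $\xi\in\Hom(\Lambda_\pi,\Q/\Z)$,
\[\int_Me(T_f)\,\xi(\omega)=\int_M\la\omega,\omega\ra\,\xi(\omega).\]
\end{lemm}

\begin{proof}
Let $\Delta\in H^4(M\times_\Sigma M;\Z)$ be the class of the diagonal, and let subscripts denote pullbacks from the two factors. On the fibre $K\times K$, the class $\Delta-\la\omega_1,\omega_2\ra$ is the sum of the pullbacks of the two point classes. The kernel of restriction to this fibre is $H^2(\Sigma;\LL\oplus\LL)$, which also comes from the two factors. Hence
\[\Delta=\la\omega_1,\omega_2\ra+a_1+b_2\qquad\text{for some }a,b\in H^4(M;\Z).\]
Put $y=\xi(\omega)$, multiply by $y_1$, and push forward to the second factor. Both $\Delta$ and $\la\omega_1,\omega_2\ra$ contribute $y$, the class $b_2$ contributes zero, and $a_1$ contributes $(\int_May)F$. So $\int_May=0$, and in the same way $\int_Mby=0$. Restricting $\Delta$ to the diagonal gives $e(T_f)=\la\omega,\omega\ra+a+b$, and the claim follows.
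\end{proof}

\subsection{Flops along roots and the proof of Theorem~\ref{t:yau}}

The modification in the next lemma is closely related to the K3 bundles over $S^2$ that Baraglia \cite{Bar} associates with roots.

\begin{lemm}\label{l:root}
If $X\to\Sigma$ is a smooth family of K3 surfaces and $\delta_1,\dots,\delta_r$ are roots, then $X[\delta_1,\dots,\delta_r]$ is diffeomorphic to the total space of a smooth family of K3 surfaces over $\Sigma$.
\end{lemm}

\begin{proof}
Pulling back by a smooth map homotopic to the identity, we may assume that the family is constant over $D$, with marked fibre $Y_*$. We treat each root $\delta$ in its own small disc inside $D$.

Choose a marked K3 surface $Y$ with Picard group $\Z\delta$. After composing the marking with $s_\delta$ if necessary, $\delta$ is the class of a smooth rational curve. Take a deformation of $Y$ over a disc as in \ref{k:flop}. By \ref{k:conn} we can attach to the centre of this disc an arc of marked K3 surfaces leading to $Y_*$.
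Map our small disc to the union of the disc and the arc as follows: holomorphically and injectively near the centre, then radially back to the centre, and then along the arc to $Y_*$. We take the map to be constant near the circle where the last two parts meet, and near the boundary.

The pulled-back family is smooth and equals $Y_*$ near the boundary. Since the union of disc and arc is contractible, its underlying bundle is the product bundle, relative to the boundary. So we have not changed the manifold $X$, but the family is now holomorphic near one fibre and contains there a curve of class $\delta$ with normal bundle $\cO(-1)^2$. By \ref{k:flop}, the flop of this curve is again a smooth family.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:yau}]
Fix a complex structure on $\Sigma$. By Theorem~\ref{t:mono} there is a holomorphic family $X\to\Sigma$ with monodromy $\rho$, and by \ref{k:conn} the marking of its base fibre is induced by a diffeomorphism with $K$. Proposition~\ref{p:comp} gives $M\cong X[v_1,\dots,v_m]$. Put
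\[c=\sum_j\phi(v_j)\in\cW,\qquad t=[\Psi(c)]\in\Lambda_\pi .\]

We claim that $4t=0$. A tautological class $\omega$ on $X$ induces one on $M$, which we denote by the same letter. For $\xi\in\Hom(\Lambda_\pi,\Q/\Z)$ consider
\[I=\int\bigl(2\la\omega,\omega\ra+p_1\bigr)\,\xi(\omega).\]
By Lemma~\ref{l:euler}, on a bundle this equals $\int(2e+p_1)\,\xi(\omega)$. It thus vanishes on $M$ by hypothesis and on $X$ by Remark~\ref{r:hyp}. On the other hand, \eqref{e:flop} gives
\[I(M)-I(X)=-\sum_j\bigl(2\la v_j,v_j\ra+4\bigr)\xi(v_j)=-4\,\xi(t).\]
As $\xi$ is arbitrary, the claim follows.

Suppose that $t=0$, which is the case when $H_2(M;\Z)$ has no $2$-torsion. Then $\Psi(c)$ is a sum of vectors of the form $u-\rho(\gamma)u$. By Lemma~\ref{l:alg} we can write
\[c=\sum_i\bigl(\phi(u_i)+\phi(-\rho(\gamma_i)u_i)\bigr)+\sum_{k=1}^r\phi(\delta_k)\]
with $u_i\in\Lambda$, $\gamma_i\in\pi$ and roots $\delta_k$. By \ref{f1} we may replace the $v_j$ by the vectors appearing in this sum. By \ref{f2} we may then replace each $-\rho(\gamma_i)u_i$ by $-u_i$, and by \ref{f1} again the pairs $u_i,-u_i$ can be omitted. Hence $M\cong X[\delta_1,\dots,\delta_r]$. By Lemma~\ref{l:root} this is the total space of a smooth family of K3 surfaces, and Theorem~\ref{t:smooth} proves (i).

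For (ii), pull $M\cong X[v_1,\dots,v_m]$ back to a finite cover of $\Sigma$. Each flopped sphere is replaced by all of its lifts, so $t$ is replaced by its transfer. Under Poincar\'e duality $\Lambda_\pi\cong H^2(\Sigma;\LL)$, the transfer becomes the pullback. Since $4t=0$, the class $t$ is the Bockstein of a class in $H^1(\Sigma;\LL/4\LL)$. A class of degree one with finite coefficients vanishes on some finite cover. On that cover $t=0$, and the preceding paragraph applies.
\end{proof}

\section{Open questions}

\subsubsection*{The two hypotheses of Theorem~\ref{t:yau}}
Does $p_1+2e$ vanish for every smooth K3 bundle over a surface? Can the class $t$, of order dividing four, be non-zero? If $t$ always vanishes, the proof above gives a complex structure on the total space of every smooth K3 bundle over a surface.

\subsubsection*{Lefschetz fibrations}
Theorem~\ref{t:mono} realizes the homological monodromy of every smooth Lefschetz fibration with K3 fibres. We have not extended the comparison of total spaces to this case.

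\subsubsection*{The degree of the Hodge bundle}
Our construction makes $\deg f_*\Omega^2_{M/C}$ very negative. It would be interesting to determine the largest degree that occurs for a given bundle and a given curve.

\end{document}
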